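# Eigenvalues at symplectic fixed points and symplectic homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a symplectic homeomorphism conjugating two symplectomorphisms preserves the moduli of all eigenvalues at a hyperbolic fixed point, and generically the whole linearization. We also extend the area-preserving case of Naishul's theorem to every dimension: Krein signatures and Conley–Zehnder indices of iterates are preserved.

## 1. Introduction

A basic question of local dynamics is how much of the linearization at a fixed point survives a continuous change of coordinates. We study it for symplectomorphisms and for changes of coordinates that are symplectic homeomorphisms, that is, local uniform limits of symplectic embeddings. The results are stated in Section 1.2.

### 1.1. Topological conjugacy and $C^0$ symplectic geometry

By the Hartman–Grobman theorem, the moduli of the eigenvalues at a hyperbolic fixed point are not topological invariants. In contrast, Naishul [Nai82] proved that the rotation angle at an elliptic fixed point of an area-preserving or holomorphic planar map is one. See [GLP96, GG97] for extensions, all in dimension two.

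In higher dimensions, the Eliashberg–Gromov theorem makes symplectic homeomorphisms a natural analogue of area-preserving homeomorphisms. They preserve characteristic foliations of coisotropic submanifolds [HLS15], but they are flexible in other respects [BO16].

Suppose such a map conjugates two hyperbolic germs. The points that stay near the origin for $k$ iterations form roughly a polydisc with areas $e^{-k\lambda_i}$, where the $\lambda_i$ are the positive Lyapunov exponents. Its volume detects $\sum\lambda_i$ and its capacity detects $\max\lambda_i$. In view of Guth's embeddings of polydiscs [Gut08], one cannot expect to recover the other exponents in this way.

### 1.2. Our results

Let $f$ and $g$ be germs of $C^\infty$ symplectomorphisms of $(\mathbb R^{2n},0)$, and set $A=Df(0)$ and $B=Dg(0)$. In Theorems 1.1 and 1.2 and Corollary 1.4 we assume that
$$h\circ f=g\circ h$$
for a germ of symplectic homeomorphism $h$ with $h(0)=0$.

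If $A$ is hyperbolic, we denote the moduli of its eigenvalues by $e^{\pm\lambda_1},\dots,e^{\pm\lambda_n}$ with $\lambda_i>0$. We call $A$ *non-resonant* if there is no relation $\lambda_i=\sum_j m_j\lambda_j$ with integers $m_j\ge0$ and $\sum_j m_j\ge2$.

**Theorem 1.1.** *Assume that $A$ and $B$ are hyperbolic.*

1. *The eigenvalues of $A$ and $B$ have the same moduli, counted with multiplicity.*
2. *If moreover $A$ and $B$ are diagonalizable over $\mathbb C$ and $A$ is non-resonant, then $A$ and $B$ are conjugate in $\mathrm{Sp}(2n,\mathbb R)$.*

For $|\zeta|=1$, the *Krein signature* $\sigma_A(\zeta)$ is the signature of the Hermitian form $i\omega(v,\bar w)$ on the generalized $\zeta$-eigenspace of $A$.

**Theorem 1.2.** *Assume that no eigenvalue of $A$ or $B$ is a root of unity.*

1. *One has $\sigma_A(\zeta)=\sigma_B(\zeta)$ for all $\zeta$. In particular, if $A$ has $2n$ distinct eigenvalues on the unit circle, then $A$ and $B$ are conjugate in $\mathrm{Sp}(2n,\mathbb R)$.*
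2. *There are lifts $\tilde A,\tilde B$ to the universal cover of $\mathrm{Sp}(2n,\mathbb R)$ with $\mu_{\rm CZ}(\tilde A^k)=\mu_{\rm CZ}(\tilde B^k)$ for all $k\ge1$.*

As far as we know, these statements were previously known only for $n=1$. We deduce Theorem 1.2 from the following rigidity of the inertia index $\tau$. It has no topological counterpart, since all triples of pairwise transverse $n$-planes in $\mathbb R^{2n}$ are linearly equivalent.

**Theorem 1.3.** *Let $L_0,L_1,L_2$ be pairwise transverse smooth Lagrangian germs at $0$. Suppose that a germ of symplectic homeomorphism maps them onto pairwise transverse smooth Lagrangian germs $L_0',L_1',L_2'$ at $0$. Then*
$$\tau(T_0L_0,T_0L_1,T_0L_2)=\tau(T_0L'_0,T_0L'_1,T_0L'_2).$$

In dimension four, the theorems settle the question for all generic fixed points.

**Corollary 1.4.** *Let $n=2$. Assume that the eigenvalues of $A$ and of $B$ are simple and are not roots of unity, and that $A$ is non-resonant if it is hyperbolic. Then $A$ and $B$ are conjugate in $\mathrm{Sp}(4,\mathbb R)$.*

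There is also a global consequence in every dimension.

**Corollary 1.5.** *Let $f$ and $g$ be Anosov symplectomorphisms of closed symplectic manifolds, conjugate by a symplectic homeomorphism $h$. Then $(f,\nu)$ and $(g,h_*\nu)$ have the same Lyapunov exponents for every ergodic $f$-invariant probability measure $\nu$.*

The proofs go as follows. First we extend a twisted form of $h\times h^{-1}$ to a compactly supported homeomorphism that preserves prescribed Lagrangian subspaces. This makes global generating functions available.

For Theorem 1.1, we integrate the differential of a graph selector around a thin rectangle. The resulting identity (3.1) has an error that is small relative to the short side, so it separates exponentially different scales. For Theorem 1.3, we use six copies of the phase space to build three global Lagrangians with a single common intersection point, and compute their inertia index in two ways.

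**Remark 1.6.** Some cases remain open. In dimension at least six, we do not treat the eigenvalues off the unit circle at a non-hyperbolic fixed point. We also do not know whether the extra assumptions in Theorem 1.1(2) are necessary.

### 1.3. Relation to earlier rigidity results

The passage to $h\times h^{-1}$ through a commutator with the exchange of factors is due to Buhovsky–Humilière–Seyfaddini [BHS21]. Their work and [LSV21] establish conjugacy invariance of Floer-theoretic data of global Hamiltonian diffeomorphisms. Membrez–Opshtein [MO21] proved $C^0$-rigidity of the area spectrum and Maslov class of closed Lagrangians. Our statements concern germs, and their proofs do not use Floer homology.

The identity (3.1) is related to Sikorav's rigidity in cotangent bundles of tori [Sik89] and to the $C^0$-rigidity of the Poisson bracket [EP10].

### 1.4. Outline of this paper

Section 2 collects facts on indices, generating functions and normal forms. Section 3 contains the extension lemma, the identity (3.1) and the proof of Theorem 1.3. Section 4 contains the proofs of the remaining statements.

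## 2. Preliminaries

We use coordinates $(q,p)$ on $\mathbb R^{2n}$. The symbol $\pm$ in index formulas denotes a sign depending only on conventions.

### 2.1. Symplectic homeomorphisms ([BO16])

Let $V,V'$ be symplectic vector spaces. A germ of homeomorphism $h\colon(V,0)\to(V',0)$ is *symplectic* if it is the uniform limit, on some closed ball $\mathbb B$ around $0$, of smooth symplectic embeddings $h_j$. After a translation we may assume $h_j(0)=0$.

By degree theory, each compact subset of $h(\operatorname{Int}\mathbb B)$ lies in $h_j(\operatorname{Int}\mathbb B)$ for large $j$, and $h_j^{-1}\to h^{-1}$ uniformly on it. Hence inverses, composites and products of such germs are symplectic, and all of them preserve volume. A germ of $C^1$ symplectomorphism is a symplectic homeomorphism, as one sees by mollifying a local generating function.

### 2.2. Inertia index and Maslov index ([KS90, §A.3], [Ike19, App. C])

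The inertia index $\tau$ of a triple of Lagrangian subspaces is alternating, additive under direct sums, and invariant under symplectic isomorphisms. It changes sign with $\omega$. On pairwise transverse triples it is locally constant, and it is the signature of a non-degenerate quadratic form canonically defined on the first subspace.

We normalize the Maslov index $\mu$ of a pair in the universal cover of the Lagrangian Grassmannian as in Asano's appendix to [Ike19]. It is antisymmetric, invariant under the universal cover $\widetilde{\rm Sp}$ of the symplectic group, and satisfies
$$\mu(\tilde\ell_0,\tilde\ell_1)+\mu(\tilde\ell_1,\tilde\ell_2)+\mu(\tilde\ell_2,\tilde\ell_0)=\tfrac12\tau(\ell_0,\ell_1,\ell_2).\tag{2.1}$$

If $\Delta$ is the diagonal, then $\mu_{\rm CZ}(\tilde A)=\pm\mu((1\times\tilde A)\tilde\Delta,\tilde\Delta)$. When $\det(1-A)\ne0$, the parity of $\mu_{\rm CZ}(\tilde A)$ is determined by the sign of this determinant. Changing the lift changes $\mu_{\rm CZ}$ by an arbitrary even integer.

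### 2.3. Generating functions ([Cha84, Sik87, Vit87, PPS03])

For a compactly supported Hamiltonian diffeomorphism $\phi$ of a symplectic vector space, let $\widetilde{D\phi}$ be the continuous $\widetilde{\rm Sp}$-valued lift of $D\phi$ that equals $1$ at infinity. These lifts satisfy the chain rule.

Let $\psi_t$ be a compactly supported Hamiltonian isotopy of $T^*\mathbb R^N$, let $M$ be the zero section, and let $M'$ be the fiber over $0$. We use two classical facts.

* The Lagrangians $\psi_t(M)$ have a smooth family of generating functions $S_t(x,\xi)$, where $S_0=Q(\xi)$ is a non-degenerate quadratic form and $\partial_\xi(S_t-Q)$ is bounded [Cha84, Sik87].
* If $z\in M$ and $(x_t,\xi_t)$ is the fiber-critical point corresponding to $\psi_t(z)$, then [Hör71, Vit87]
$$\mu(\widetilde{D\psi_t}(z)\tilde M,\tilde M')-\mu(\tilde M,\tilde M')=\pm\tfrac12\bigl(\operatorname{sgn}\partial_\xi^2S_t(x_t,\xi_t)-\operatorname{sgn}Q\bigr).\tag{2.2}$$

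**Lemma 2.1.** *Let $M_0,M_1,M_2$ be pairwise transverse Lagrangian subspaces and let $\phi_0,\phi_1,\phi_2$ be compactly supported Hamiltonian diffeomorphisms. Assume that any two of the Lagrangians $\Lambda_i=\phi_i(M_i)$ meet only at $0$, and transversally. Then*
$$\tau(T_0\Lambda_0,T_0\Lambda_1,T_0\Lambda_2)=\tau(M_0,M_1,M_2).$$

*Proof.* Choose lifts $\tilde M_i$, and set $z_i=\phi_i^{-1}(0)$ and $\tilde\ell_i=\widetilde{D\phi_i}(z_i)\tilde M_i$. By (2.1) it suffices to show $\mu(\tilde\ell_a,\tilde\ell_b)=\mu(\tilde M_a,\tilde M_b)$ for $a\ne b$.

With $\psi_1=\phi_b^{-1}\phi_a$, the left-hand side equals $\mu(\widetilde{D\psi_1}(z_a)\tilde M_a,\tilde M_b)$. Regard $M_a$ as the zero section and $M_b$ as the fiber over $0$. The function $S_1(0,\cdot)$ has exactly one critical point, and it is non-degenerate. Since $\partial_\xi(S_1-Q)$ is bounded, Morse theory shows that its index is that of $Q$. Now apply (2.2). ∎

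Let $\phi$ be a compactly supported Hamiltonian diffeomorphism of $\mathbb R^{2N}$, and write $\phi(q,p)=(q',p')$. The map $(q,p,q',p')\mapsto(q,p';p-p',q'-q)$ takes the graph of $\phi$ to a Lagrangian in $T^*\mathbb R^{2N}$. This Lagrangian extends to a Hamiltonian deformation of the zero section of $T^*S^{2N}$.

The graph selector theorem [Cha91, PPS03] gives a Lipschitz function whose differential lies in this Lagrangian almost everywhere. Adding $\langle q,p'\rangle$, we obtain a locally Lipschitz function $\Psi(q,p')$ with
$$d\Psi(q,p')\in Z_\phi(q,p'):=\{(p,q')\mid\phi(q,p)=(q',p')\}\quad\text{almost everywhere.}$$
We use the notation $Z_\phi$ for homeomorphisms as well.

**Lemma 2.2.** *Let $\Sigma$ be a homeomorphism of $\mathbb R^{2N}$ that is a uniform limit of Hamiltonian diffeomorphisms supported in a fixed compact set. Let $b_0,\dots,b_m=b_0$ be a closed polygon in the $(q,p')$-space. Then there are $c_l\in[b_{l-1},b_l]$ and $\xi_l\in\operatorname{conv}Z_\Sigma(c_l)$ such that*
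$$\sum_l\langle\xi_l,b_l-b_{l-1}\rangle=0.$$

*Proof.* For smooth $\phi$, the Clarke differential of $\Psi$ at $c$ is contained in $\operatorname{conv}Z_\phi(c)$ [Cla83, Thm. 2.5.1]. Apply Lebourg's mean value theorem [Cla83, Thm. 2.3.7] to each side and add the increments of $\Psi$.

For the approximants of $\Sigma$, the sets $Z_\phi(c)$ are uniformly bounded along the polygon, and limits of their points lie in $Z_\Sigma$. We pass to a subsequence, using Carathéodory's theorem on convex hulls. ∎

### 2.4. Normal forms at hyperbolic fixed points ([BLW96])

Assume that $A$ is hyperbolic. Let $E_\lambda\subset\mathbb R^n$ be the span of the basis vectors $e_i$ with $\lambda_i=\lambda$, and define $E_{>\lambda}$ and $E_{\ge\lambda}$ similarly.

After a linear symplectic change of coordinates, $A(q,p)=(Pq,{}^tP^{-1}p)$, where $P$ preserves each $E_\lambda$ and has eigenvalues of modulus $e^\lambda$ there. If $A$ is diagonalizable, we arrange that $P=e^\lambda O$ on $E_\lambda$, with $O$ orthogonal. For a multi-index $a$, put $a\cdot\lambda=\sum a_i\lambda_i$.

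**Proposition 2.3.** *After conjugating by a germ of symplectic homeomorphism, one has $f=A\circ\varphi_R$. Here $\varphi_R$ is the time-one map of a polynomial Hamiltonian $R$, all of whose monomials $q^ap^b$ satisfy*
$$|a|+|b|\ge3,\qquad a\cdot\lambda=b\cdot\lambda.\tag{2.3}$$

*Proof.* Suppose $f=A\circ\varphi_R\circ\varphi_T+O(|z|^m)$, where $R$ satisfies (2.3) and $T$ is homogeneous of degree $m\ge3$. Conjugation by $\varphi_K$, with $K$ homogeneous of degree $m$, adds $\pm(K\circ A-K)$ to $T$.

The operator $K\mapsto K\circ A-K$ is invertible on the span of the monomials with $a\cdot\lambda\ne b\cdot\lambda$. We can therefore remove these monomials from $T$ and absorb the others into $R$. By induction, the claim holds up to any finite order.

The symplectic Sternberg theorem [BLW96] states that two smooth symplectic germs with the same hyperbolic linear part and the same jet of sufficiently high order are conjugate by a $C^1$ symplectomorphism. This finishes the proof. ∎

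## 3. Rigidity of germs of symplectic homeomorphisms

### 3.1. Extension to compactly supported maps

**Lemma 3.1.** *Let $h=\lim h_j\colon(V,0)\to(V',0)$ be as in Section 2.1. Let $(L,L')$ run through finitely many pairs of Lagrangian subspaces with $h(L)=L'$ as germs. For large $j$ there are Hamiltonian diffeomorphisms $\Sigma_j$ of $V'\times V$, supported in a fixed compact set and converging uniformly to a homeomorphism $\Sigma$, such that:*

1. *on a fixed neighborhood of $0$, one has $\Sigma_j(z',z)=(h_j(z),-h_j^{-1}(z'))$;*
2. *$\Sigma(L'\times L)=L'\times L$ for each of the given pairs.*

*Proof.* Shrink $\mathbb B$ so that $h(\mathbb B\cap L)=h(\mathbb B)\cap L'$ for each pair. On $V\times V$, the function $G(z_1,z_2)=\pm\omega(z_1,z_2)$ generates the rotation
$$(z_1,z_2)\mapsto(z_1\cos t+z_2\sin t,\ -z_1\sin t+z_2\cos t).$$
Let $\chi$ be a cut-off function supported in $\operatorname{Int}(\mathbb B\times\mathbb B)$ and equal to $1$ near $0$. Let $\sigma$ be the time-$\pi/2$ map of $\chi G$.

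Near $0$ we have $\sigma(z_1,z_2)=(z_2,-z_1)$. Since $\chi G$ vanishes on the Lagrangian $L\times L$, the map $\sigma$ preserves it. Set
$$\Sigma_j=(h_j\times\mathrm{id})\circ\sigma\circ(h_j\times\mathrm{id})^{-1},$$
extended by the identity, and define $\Sigma$ in the same way from $h$. Uniform convergence follows from Section 2.1, and both properties follow from the formula. ∎

### 3.2. An identity for thin rectangles

**Proposition 3.2.** *Let $h$ be a germ of symplectic homeomorphism of $(\mathbb R^{2n},0)$ that maps $\{q=0\}$ onto itself. Define $\beta$ by $h(0,\beta(x))=(0,x)$. There is a function $\varepsilon(r)$, tending to $0$ as $r\to0$, with the following property. For all small $x,y\in\mathbb R^n$, one has*
$$\bigl|\langle\beta(x),y\rangle-\langle x,w\rangle\bigr|\le2\,\varepsilon(|y|)\,|y|\tag{3.1}$$
*for some $w$ in the convex hull of*
$$\bigl\{\,q'\ \big|\ h(y,p)=(q',sx)\text{ for some }s\in[0,1]\text{ and }p\text{ with }|p-\beta(sx)|\le\varepsilon(|y|)\,\bigr\}.$$

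*Proof.* Take $\Sigma$ from Lemma 3.1 with $L=L'=\{q=0\}$. Consider the base point $b(x,y)$ at which the input has $q$-coordinates $(0,y)$ and the output has $p$-coordinates $(x,0)$.

For $y=0$, any input corresponding to $Z_\Sigma(b(x,0))$ lies in $L'\times L$, and so does its image. The image is therefore $((0,x),0)$, and the input is $(0,(0,\beta(x)))$.

By compactness, the inputs corresponding to $Z_\Sigma(b(x,y))$ lie within distance $\varepsilon(|y|)$ of this point, uniformly for small $x$. Here we may take $\varepsilon$ non-decreasing, with limit $0$ at $0$. In particular, these inputs lie in the region where $\Sigma(z',z)=(h(z),-h^{-1}(z'))$.

Apply Lemma 2.2 to the rectangle with vertices $b(0,0)$, $b(x,0)$, $b(x,y)$, $b(0,y)$. The four sides contribute as follows.

* The first side contributes $0$, because the output has vanishing $q$-coordinates there.
* The second contributes $\langle\beta(x),y\rangle$, up to $\varepsilon(|y|)|y|$.
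* The third contributes $-\langle x,w\rangle$, with $w$ as in the statement.
* The fourth contributes $-\langle\beta(0),y\rangle=0$, up to $\varepsilon(|y|)|y|$.

The contributions sum to zero, which gives (3.1). ∎

### 3.3. Rigidity of the inertia index

*Proof of Theorem 1.3.* Denote the germ by $h\colon(V,0)\to(V',0)$, and the two indices by $\tau$ and $\tau'$.

(a) We may assume that all six Lagrangians are linear. Indeed, in suitable Darboux coordinates $L_0$ and $L_1$ are the axes, and $L_2$ is the graph of the differential of a function with a non-degenerate critical point. The cotangent lift of a Morse chart makes this function quadratic. The same applies to the $L_i'$.

(b) Take indices modulo $3$. Let $\mathbf h=h\times h\times h$, with approximants $\mathbf h_j=h_j\times h_j\times h_j$, and set
$$\mathbf L_i=L_i\times L_{i+1}\times L_{i+2},\qquad\mathbf L'_i=L'_i\times L'_{i+1}\times L'_{i+2}.$$
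The triple $(\mathbf L_i)_i$ is pairwise transverse with index $3\tau$, and $(\mathbf L_{-i})_i$ has index $-3\tau$. The same holds with primes.

Let $\pi_i$ be the cyclic permutation of the three factors with $\pi_i\mathbf L_i=\mathbf L_{-i}$. It commutes with $\mathbf h_j$. Take $\Sigma_j$ from Lemma 3.1 for $\mathbf h$ and the three pairs $(\mathbf L_i,\mathbf L_i')$, and put
$$M_i=\mathbf L'_i\times\mathbf L_{-i},\qquad\phi_{i,j}=(1\times\pi_i)\circ\Sigma_j\circ(1\times\pi_i)^{-1},\qquad\Lambda_{i,j}=\phi_{i,j}(M_i).$$

As $j\to\infty$, the maps $\phi_{i,j}$ converge uniformly to a homeomorphism preserving $M_i$. Thus $\Lambda_{i,j}$ lies within distance $o(1)$ of $M_i$. Since the $M_i$ are pairwise transverse, all pairwise intersections of $\Lambda_{0,j},\Lambda_{1,j},\Lambda_{2,j}$ lie within distance $o(1)$ of $0$.

(c) Set $\Theta_j=\mathbf h_j\times(-\mathbf h_j^{-1})$. On a fixed neighborhood of $0$, Lemma 3.1(1) gives $\phi_{i,j}(z',z)=\Theta_j(\pi_i^{-1}z,\pi_iz')$. Hence, on a smaller fixed neighborhood,
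$$\Lambda_{i,j}=\Theta_j(\mathbf L_i\times\mathbf L'_{-i}).$$

The symplectic embedding $\Theta_j$ does not depend on $i$. So for large $j$ the three Lagrangians meet pairwise only at $0$, transversally, and their inertia index there is $3\tau-3\tau'$.

By Lemma 2.1 this number equals $\tau(M_0,M_1,M_2)=3\tau'-3\tau$. Therefore $\tau=\tau'$. ∎

## 4. Eigenvalues at fixed points

In Sections 4.1 and 4.2 we assume that $A$ and $B$ are hyperbolic, and that $f$ and $g$ are in the normal form of Proposition 2.3. Primes denote the objects attached to $g$.

### 4.1. Moduli of hyperbolic eigenvalues

**Lemma 4.1.** *Let $0<\delta<1$. There are continuous functions $N^u(q)$ and $N^s(p)$, comparable to $\max_i|q_i|^{1/\lambda_i}$ and $\max_i|p_i|^{1/\lambda_i}$ respectively, such that on a neighborhood $U$ of $0$,*
$$e^{1-\delta}N^u\le N^u\circ f\le e^{1+\delta}N^u,\qquad N^s\circ f\le e^{-1+\delta}N^s.$$

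*Proof.* Choose a norm on each $E_\lambda$ for which $P$ multiplies lengths by factors between $e^{\lambda(1-\delta/2)}$ and $e^{\lambda(1+\delta/2)}$. For $M\ge1$, set $N^u(q)=\max_\lambda(M|q_\lambda|)^{1/\lambda}$, where $q_\lambda$ is the $E_\lambda$-component of $q$.

Along the flow of $R$, the derivative $\dot q_i$ is a combination of monomials $q^ap^{b-e_i}$. By (2.3), each has $a\cdot\lambda=b\cdot\lambda\ge\lambda_i$, and $|a|\ge2$ or $|b|\ge2$. For $N^u\le1$ and $|p|\le1$, it follows that
$$M|\dot q_\lambda|\le C(M^{-1}+|p|)\,(N^u)^\lambda,$$
with $C$ independent of $M$.

Take $M$ large and then $U$ small. Then $\varphi_R$ changes $\log N^u$ by at most $\delta/2$, which proves the first assertion. The argument for $N^s$ is symmetric. ∎

Fix $\delta$. Choose a box $\mathcal B=\{N^u\le\eta,\ N^s\le\eta\}\subset U\cap h^{-1}(U')$ on which $hf=gh$. By Lemma 4.1, $\{q=0\}$ is the local stable set of both maps. So $h$ preserves it and Proposition 3.2 applies.

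*Proof of Theorem 1.1(1).* Let $(q,p)\in\mathcal B$ and $h(q,p)=(q',p')$. If $N^u(q)\le\eta e^{-k(1+\delta)}$, then the first $k$ iterates of $(q,p)$ lie in $\mathcal B$. Those of $(q',p')$ then lie in $U'$, so $N'^u(q')\le Ce^{-k(1-\delta)}$. Thus
$$N'^u(q')\le C\,N^u(q)^\kappa,\qquad\kappa=\frac{1-\delta}{1+\delta}.\tag{4.1}$$
We take $\delta$ so small that $\kappa\lambda'_j>\lambda_i$ whenever $\lambda_j'>\lambda_i$.

Fix $\lambda>0$, a small $x\in E'_{>\lambda}$, and an index $i$ with $\lambda_i\le\lambda$. Apply (3.1) with $y=te_i$ and let $t\to0^+$. By (4.1), the vector $w$ satisfies $|w_j|\le Ct^{\kappa\lambda_j'/\lambda_i}$. This is $o(t)$ when $\lambda'_j>\lambda$. Hence $\langle x,w\rangle=o(t)$, and (3.1) gives $\langle\beta(x),e_i\rangle=0$.

So the continuous injection $\beta$ maps a neighborhood of $0$ in $E'_{>\lambda}$ into $E_{>\lambda}$. By invariance of domain, $\dim E'_{>\lambda}\le\dim E_{>\lambda}$. Exchanging $f$ and $g$ gives equality for every $\lambda$. ∎

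The proof also shows that, as germs,
$$\beta(E'_{>\lambda})=E_{>\lambda},\qquad\beta(E'_{\ge\lambda})=E_{\ge\lambda}.\tag{4.2}$$

### 4.2. Arguments of hyperbolic eigenvalues

Assume the hypotheses of Theorem 1.1(2). By part (1), $B$ is also non-resonant.

**Lemma 4.2.** *If $\delta$ is small enough, every orbit segment $(q(t),p(t))_{0\le t\le k}$ of $f$ in $U$ satisfies*
$$|q(k)-P^kq(0)|+|p(k)|\le Ce^{-ck},$$
*with constants $C,c>0$ independent of the segment.*

*Proof.* Lemma 4.1 gives $N^u(q(t))\le Ce^{-(1-\delta)(k-t)}$ and $N^s(p(t))\le Ce^{-(1-\delta)t}$. In particular $p(k)$ is exponentially small.

By non-resonance, each monomial $q^ap^b$ of $R$ has $|b|\ge2$. If $b_i\ge1$, the number $\nu=a\cdot\lambda=b\cdot\lambda$ therefore satisfies $\nu-\lambda_i\ge\lambda_{\min}$, where $\lambda_{\min}=\min_j\lambda_j$.

Write $q(t+1)=P(q(t)+r(t))$. Then $|r_i(t)|$ is bounded by a finite sum of terms $C(N^u)^\nu(N^s)^{\nu-\lambda_i}$. It follows that
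$$e^{(k-t)\lambda_i}|r_i(t)|\le C\exp\bigl(\delta k\lambda_i-(1-\delta)k\lambda_{\min}\bigr).$$
Since $q(k)-P^kq(0)=\sum_{t<k}P^{k-t}r(t)$, the claim follows for small $\delta$. ∎

*Proof of Theorem 1.1(2).* Take $\delta$ so that Lemma 4.2 applies to both $f$ and $g$. Fix an exponent $\lambda$ and small vectors $y\in E_\lambda$ and $x\in E'_\lambda$. Let $\gamma(y)$ be the $q$-coordinate of $h(y,0)$.

(a) Consider the orbit of $(P^{-k}y,p)$, with $p$ small and $k$ large. Let $k'\le k$ be maximal such that the orbit stays in $\mathcal B$ up to time $k'$. Then $k'\to\infty$ as $k\to\infty$, so Lemma 4.2 gives $q(k')=P^{k'-k}y+o(1)$.

Since $y$ is small, Lemma 4.1 shows that the next iterate is still in $\mathcal B$. Hence $k'=k$, and the $k$-th iterate tends to $(y,0)$, uniformly in $p$.

Now write $h(P^{-k}y,p)=(q',p')$. Lemma 4.2 for $g$ gives
$$q'=P'^{-k}\bigl(\gamma(y)+o(1)\bigr),$$
again uniformly in $p$.

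(b) Apply (3.1) to $x$ and $P^{-k}y$, and multiply by $e^{k\lambda}$. We obtain
$$\langle\beta(x),O^{-k}y\rangle=\langle x,O'^{-k}\gamma(y)\rangle+o(1).$$
The orthogonal groups are compact, so $(O^k,O'^k)$ tends to the identity along some sequence $k\to\infty$. Using this sequence and its shift by one, we get
$$\langle\beta(x),y\rangle=\langle x,\gamma(y)\rangle,\qquad\langle\beta(x),O^{-1}y\rangle=\langle x,O'^{-1}\gamma(y)\rangle.$$

By the first equality, the $E_\lambda$-component of $\beta(x)$ is $Tx$ for a linear map $T\colon E'_\lambda\to E_\lambda$. Moreover, the $E'_\lambda$-component of $\gamma(y)$ is ${}^tTy$. The second equality then says $OT=TO'$.

If $x$ is small and $Tx=0$, then (4.2) gives $\beta(x)\in E_{>\lambda}$, hence $x\in E'_{>\lambda}$, hence $x=0$. So $T$ is an isomorphism. Thus $P$ and $P'$ are conjugate on each block, and $A$ and $B$ are symplectically conjugate. ∎

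### 4.3. Eigenvalues on the unit circle

Let $\Gamma_k$ be the graph of $A^k$ in $(\mathbb R^{2n}\times\mathbb R^{2n},-\omega\oplus\omega)$. For $k,l\ge1$, set $\tau_A(k,l)=\tau(\Gamma_0,\Gamma_k,\Gamma_{k+l})$. Write $e(x)=e^{2\pi ix}$ and $(\!(x)\!)=x-\lfloor x\rfloor-\frac12$. The next lemma is a standard computation of Meyer's cocycle (cf. [BG92]).

**Lemma 4.3.** *Assume that no eigenvalue of $A$ is a root of unity, and put*
$$\Phi_A(k)=\sum_{0<\theta<1/2}\sigma_A(e(\theta))\,(\!(k\theta)\!).$$
*Then $\tau_A(k,l)=\pm4\bigl(\Phi_A(k)+\Phi_A(l)-\Phi_A(k+l)\bigr)$.*

*Proof.* Deform the unipotent part of $A$ to the identity. This preserves the Krein signatures and the transversality of the three graphs. So we may assume that $A$ is a direct sum of a hyperbolic matrix and plane rotations. Both sides are additive.

A hyperbolic matrix commutes with the anti-symplectic involution equal to $1$ on its unstable space and $-1$ on its stable space. Hence its index is zero.

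For a rotation through $2\pi\theta$, the quadratic form defining $\tau$ is a non-degenerate rotation-invariant form on a plane. So $\tau=\pm2$, according to the cyclic order of $1$, $e(k\theta)$, $e((k+l)\theta)$. This order is positive exactly when $(\!(k\theta)\!)+(\!(l\theta)\!)-(\!((k+l)\theta)\!)$ equals $-\frac12$; otherwise that quantity equals $\frac12$. Replacing $\theta$ by $-\theta$ changes the signs of both $\sigma_A(e(\theta))$ and $(\!(k\theta)\!)$, which gives the formula. ∎

*Proof of Theorem 1.2.* The symplectic homeomorphism $h\times h$ maps the graph of $f^k$ onto the graph of $g^k$. For distinct $k$, these graphs are transverse at $0$. Theorem 1.3 gives
$$\tau_A(k,l)=\tau_B(k,l)\qquad(k,l\ge1).\tag{4.3}$$

(1) By Lemma 4.3, the function $\Phi_A-\Phi_B$ is additive. It is also bounded, so it vanishes. Put $c_\theta=\sigma_A(e(\theta))-\sigma_B(e(\theta))$. Suppose that the finite set $I=\{\theta\in(0,\frac12)\mid c_\theta\ne0\}$ is non-empty.

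The elements of $I$ are irrational. Hence the relation "$m\theta\equiv\theta'\pmod 1$ for some integer $m$" is a partial order on $I$. Choose $\theta_0\in I$ that is not congruent to a multiple of any other element of $I$.

For irrational $\theta$, Weyl equidistribution and the Fourier series of $(\!(x)\!)$ give
$$\lim_{K\to\infty}\frac1K\sum_{k=1}^K(\!(k\theta)\!)\,e(-k\theta_0)=\begin{cases}-\dfrac1{2\pi im}&\text{if }m\theta\equiv\theta_0\pmod1,\\[4pt]0&\text{if there is no such integer }m.\end{cases}$$
Applying this to $\sum_\theta c_\theta(\!(k\theta)\!)=0$ yields $c_{\theta_0}=0$, a contradiction. Since $\sigma_A(\bar\zeta)=-\sigma_A(\zeta)$, all Krein signatures agree.

Suppose that $A$ has $2n$ distinct eigenvalues on the unit circle. Each has signature $\pm1$, so $B$ has the same eigenvalues with the same signatures. Both matrices are then symplectic direct sums of the same plane rotations.

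(2) The sign of $\det(1-A)$ is the fixed point index of $f$, which is a topological invariant. So we can choose lifts with $\mu_{\rm CZ}(\tilde A)=\mu_{\rm CZ}(\tilde B)$. By (2.1),
$$\mu_{\rm CZ}(\tilde A^{l+1})-\mu_{\rm CZ}(\tilde A^l)-\mu_{\rm CZ}(\tilde A)=\pm\tfrac12\tau_A(1,l),$$
and likewise for $B$. The claim follows from (4.3) by induction on $l$. ∎

### 4.4. Dimension four and Anosov maps

*Proof of Corollary 1.4.* A simple eigenvalue on the unit circle has non-zero signature. By Theorem 1.2, $A$ and $B$ therefore have the same eigenvalues on the unit circle, with the same signatures. If there are four of them, or none, we conclude by Theorem 1.2 or Theorem 1.1.

In the remaining case, $A$ has one elliptic pair and one real pair. The sign of the real pair is determined by the fixed point index. It remains to recover its larger modulus $e^\lambda$.

Straighten a $C^1$ center-stable manifold to $\{u=0\}$, in coordinates $(u,v)\in\mathbb R\times\mathbb R^3$. Given a small $\delta>0$, for a suitable norm and near $0$ we have
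$$e^{\lambda-\delta}|u|\le|u\circ f|\le e^{\lambda+\delta}|u|,\qquad|v\circ f|\le e^{2\delta}|v|+\delta|u|.$$
For every sufficiently small neighborhood $U$ of $0$, the set $U_k=\bigcap_{t=0}^kf^{-t}(U)$ therefore satisfies
$$\{|u|\le ce^{-k(\lambda+\delta)},\ |v|\le ce^{-2k\delta}\}\subset U_k\subset U\cap\{|u|\le Ce^{-k(\lambda-\delta)}\}.$$
Thus $\lambda$ is the limit, as $U$ shrinks, of the exponential decay rate of $\operatorname{vol}U_k$. The map $h$ preserves volume and takes $U_k$ to the corresponding set for $g$ and $h(U)$. So $\lambda$ is the same for $f$ and $g$. ∎

*Proof of Corollary 1.5.* By Theorem 1.1(1), applied to iterates, corresponding periodic orbits of $f$ and $g$ have the same exponents.

The conjugacy $h$ is Hölder continuous [KH95, Thm. 19.1.2], so $Df\oplus e^c(Dg\circ h)$ is a Hölder cocycle over $f$. For large $c$, its ordered exponents for any ergodic measure are those of $f$, followed by those of $g$ shifted by $c$.

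Kalinin's theorem [Kal11, Thm. 1.4] states that the exponents of a Hölder linear cocycle over an Anosov diffeomorphism, for any ergodic measure, are limits of its exponents at periodic orbits. Applying it to this cocycle gives the result. ∎
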